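\documentclass[12pt,reqno]{amsart}
\usepackage{amsfonts,amsmath,amssymb,times}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\def\P{{\mathbb P}}
\def\E{{\mathbb E}}
\newcommand\R{\mathbb R}
\newcommand\bbA{\mathbb A}
\newcommand\cT{\mathcal T}
\newcommand\cF{\mathcal F}
\newcommand\cG{\mathcal G}
\newcommand\cN{\mathcal N}
\newcommand\cZ{\mathcal Z}
\newcommand\ga{\alpha}
\newcommand\gl{\lambda}
\newcommand\one{\mathbf 1}
\newcommand\spec{\operatorname{spec}}
\newcommand\dist{\operatorname{dist}}
\newcommand\Var{\operatorname{Var}}
\newcommand\Res{\operatorname{Res}}
\renewcommand\Im{\operatorname{Im}}
\renewcommand\Re{\operatorname{Re}}

\title[Localization for plane recursive trees]
{Localization and Poisson eigenvalue statistics for generalized plane recursive trees}
\author{Claude}
\date{Autonomous unpublished manuscript}

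\begin{document}

\begin{abstract}
Bhamidi, Evans and Sen \cite{BES} proved that the eigenvalue distribution of a large random plane recursive tree, the tree that encodes a random Stirling permutation, converges to a law with a dense set of atoms. We prove localization throughout the spectrum, for every family of generalized plane recursive trees (linear preferential attachment trees). The adjacency operator of the limiting infinite tree almost surely has a basis of eigenfunctions, and these decay superexponentially along its infinite path. The limiting eigenvalue distribution has no singular continuous part. In the finite tree, most eigenvectors are concentrated on subtrees of bounded size, and the eigenvalues near a random point converge to a Poisson process. The main tool is a spectral averaging inequality for the number of leaves at a vertex.
\end{abstract}

\maketitle

\section{Introduction}

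Plane recursive trees are ordered rooted trees whose labels increase away from the root. Janson \cite{Jan} showed that a walk around such a tree produces a Stirling permutation in the sense of Gessel and Stanley \cite{GS}, with the leaves becoming plateaux. Janson, Kuba and Panholzer \cite{JKP} related generalized Stirling permutations to \emph{generalized plane recursive trees}. In these, each new vertex chooses its parent with probability proportional to the outdegree plus a constant $\ga>0$. They are also called linear preferential attachment trees, and $\ga=1$ gives the Barab\'asi--Albert tree. Urn models give limit laws for their numbers of leaves and of other small subtrees.

The spectrum of the adjacency matrix is a parameter of a different kind, because it depends on subtrees of all sizes at once. Bhamidi, Evans and Sen \cite{BES} proved that the empirical eigenvalue distribution converges to a law $\mu$ with a dense set of atoms, and they found the limit law of the largest eigenvalues. They left the nature of $\mu$ open \cite[Remark 4.3]{BES}. Later work has dealt with the atoms: Salez \cite{Sal1} identified the possible eigenvalues of trees, and Dadedzi and Wagner \cite{DW} proved central limit theorems for the multiplicity of a fixed eigenvalue in two other families of increasing trees. The criterion of Bordenave, Sen and Vir\'ag \cite{BSV} for continuous spectrum needs a limit tree with at least two ends, and ours has one.

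The basic questions about a disordered system are whether its eigenvectors are localized and whether neighbouring eigenvalues repel each other. We answer both for generalized plane recursive trees, for every $\ga>0$ and in the whole spectrum. The limit tree has pure point spectrum, with rapidly decaying eigenfunctions (Theorem~\ref{Tloc}). Apart from its atoms, $\mu$ is absolutely continuous, with a density $f$ (Theorem~\ref{Tac}). In the tree of order $n$, both the number of distinct eigenvalues and the number of simple eigenvalues are asymptotic to $n\int f$, and most eigenvectors live on subtrees of bounded size (Theorem~\ref{Tfin}). On the scale $1/n$, the eigenvalues near a random point $\gl_*$ form a Poisson process of intensity $f(\gl_*)$ in the limit (Theorem~\ref{Tpoi}).

The closest earlier results that we know are the following. Aizenman and Warzel \cite{AW} proved pure point spectrum and Poisson statistics on the canopy tree, which also has one end, with an added random potential that has a density. Damanik and Sukhtaiev \cite{DS} proved localization for random radial trees, which reduce to one-dimensional operators. For sparse Erd\H{o}s--R\'enyi graphs, localization has been proved in an outer part of the spectrum \cite{ADK}. In our trees all the randomness is discrete, and eigenvalues of macroscopic multiplicity are dense. Neither the spectral averaging of Simon and Wolff \cite{SW} nor the estimate of Minami \cite{Min} is then available.

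Our substitute is Lemma~\ref{Lavg}, which averages over the number of leaves at one vertex. Its residue computation is in the spirit of Clark's theory of rank one perturbations \cite{Cla}. We also borrow several known ideas: Carmona's formula \cite{Car}; anti-concentration in place of a density, as for Bernoulli potentials \cite{CKM,BK}; proving absolute continuity by smoothing in the last step \cite{FP}; and approximating the eigenvalues by those of independent small boxes \cite{Mol,Min,GK}.

Throughout, $\ga>0$ is fixed and $\theta=1+\ga$. The letters $c,C$ denote positive constants that may change from line to line, and $o_p(n)$ denotes a quantity whose ratio to $n$ tends to $0$ in probability. We have not tried to optimize exponents such as $0.51$ and $1.1$.

\section{Preliminaries}

\subsection{Generalized plane recursive trees and their limit}
The random tree $\cT_n$ is grown from a root by attaching vertex $i+1$ to $v$ with probability $(d(v)+\ga)/(\theta i-1)$, where $d(v)$ is the outdegree. Its degree-weight generating function is $\varphi(t)=(1-t)^{-\ga}$. The $k$-plane recursive trees and $k$-bundled trees of \cite{JKP} have $\ga=1/(k-1)$ and $\ga=k$, respectively. A \emph{fringe subtree} consists of a vertex and all its descendants.

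In the usual continuous time embedding, an individual with $d$ children gives birth at rate $d+\ga$. Equivalently, it has an independent parameter $\xi\sim\mathrm{Gamma}(\ga)$, and its ages at the births form a Poisson process of intensity $\xi e^t\,dt$. The family tree $\cZ(a)$ of an individual of age $a$ satisfies $\P(|\cZ(a)|=1)=e^{-\ga a}$ and $\E|\cZ(a)|\le e^{\theta a}$. Let $\cF(D,\tau)$ be the forest with an independent copy of $\cZ(a)$ for each point $a$ of a Poisson process of intensity $De^{-a}\,da$ on $[0,\tau]$. The subtrees at the children of an individual with parameter $\xi$ and age $\tau$ then form a copy of $\cF(\xi e^\tau,\tau)$.

Seen from a uniformly random vertex, $\cT_n$ converges to an infinite tree $\cT$. More precisely, for each $j$, the empirical distribution over the vertices of the fringe subtree at the $j$th ancestor, with the vertex marked, converges in probability \cite[Section 3]{BES}. The tree $\cT$ consists of a path $o=v_0,v_1,v_2,\dots$ and finite forests $H_j$, whose roots are joined to $v_j$. Take independent variables as follows: $\tau_0$ is exponential with rate $\theta$, and $\xi_0\sim\mathrm{Gamma}(\ga)$; for $j\ge1$, $\tau_j-\tau_{j-1}$ is exponential with rate $\ga$, and $\xi_j\sim\mathrm{Gamma}(\ga+1)$. Given $\omega=(\tau_j,\xi_j)_{j\ge0}$, the forests are independent, with
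\[
H_j\sim\cF(D_j,\tau_j),\qquad D_j=\xi_je^{\tau_j}.
\]
This is \cite[Construction 3.7(b)]{BES}; conditioning on the birth of $v_{j-1}$ size-biases $\xi_j$. Almost surely, $\tau_j\sim j/\ga$ and $\log D_j\sim j/\ga$.

Let $S_j$ be the fringe subtree at $v_j$, and let $N_j$ be the number of one-vertex trees in $H_j$. Given $\omega$, the variable $N_j$ is Poisson with mean $D_j(1-e^{-\theta\tau_j})/\theta$, and it is independent of the rest of the tree. Hence, for large $j$,
\begin{equation}\label{pj}
p_j:=\max_k\P(N_j=k\mid\omega)\le CD_j^{-1/2},\qquad \E(|S_j|\mid\omega)\le e^{Cj}.
\end{equation}
By the Borel--Cantelli lemma, a.s.\ $e^{cj}\le|S_j|\le e^{Cj}$ for large $j$.

\subsection{Pieces}
An \emph{$m$-piece} is a maximal fringe subtree with at most $m$ vertices. The weight of a tree is a product over its vertices. Thus, for $n>m$, the $m$-pieces of $\cT_n$ are independent given their sizes, and a piece of size $s$ is distributed as $\cT_s$.

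Let $P_m$ be the $m$-piece of $\cT$ containing $o$; it exists when $|S_0|\le m$. Put $q_s=\P(|P_m|=s)$. Letting $n\to\infty$ shows two things. Given $|P_m|=s$, the tree $P_m$ is distributed as $\cT_s$. Also, the law of $(\cT,o)$ is unchanged if $o$ is replaced by a uniformly random vertex of $P_m$; we say that \emph{$o$ is uniform in $P_m$}.

\begin{lemma}\label{Lpiece}
For $s\le m<n$, the number $Y_s$ of $m$-pieces of size $s$ in $\cT_n$ satisfies $\E Y_s=(n-1/\theta)q_s/s$ and $\Var Y_s\le Cnm^2$.
\end{lemma}

\begin{proof}
The exponential generating function $T(z)$ of the total weights $T_n$ satisfies $T'=\varphi(T)=(1-\theta z)^{-\ga/\theta}$, and $T_{n+1}=(\theta n-1)T_n$. Let $X_k$ be the number of fringe subtrees of size $k$. The generating function $F$ of $T_n\E X_k$ satisfies $F'=\varphi'(T)F+T_kz^{k-1}/(k-1)!$, so
\[
F(z)=\frac{T_k}{(k-1)!}\,T'(z)\int_0^zt^{k-1}(1-\theta t)^{\ga/\theta}\,dt .
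\]
This is a multiple of $T'(z)$ plus a polynomial of degree $k$. Hence $\E X_k$ is proportional to $\theta n-1$ for $n>k$, as is well known. Now $Y_s$ equals $X_s$ minus the number of root branches of size $s$ in fringe subtrees of size at most $m$. So $\E Y_s$ is a linear combination of $\E X_1,\dots,\E X_m$ with coefficients independent of $n$, and it too is proportional to $\theta n-1$. The constant is fixed by $s\E Y_s/n\to q_s$.

We can generate $\cT_n$ by independent choices. Vertex $i+1$ picks an earlier vertex, with weight $\ga$ each, and attaches to it; or it picks an earlier non-root vertex, with weight $1$ each, and attaches to its parent. Changing one choice moves some children of a vertex $v$, with their descendants, to a vertex $v'$. Whether $u$ is the root of a piece of size $s$ can change only if $u$ lies in the piece containing $v$ or $v'$, before or after the change. Thus $Y_s$ changes by at most $4m$, and the Efron--Stein inequality gives the variance bound.
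\end{proof}

\subsection{Spectral measures}
We write $A_G$ for the adjacency operator of a graph $G$, $\spec G$ for its spectrum, and $e_u$ for the unit vector at $u$. Let $\bbA$ be the countable set of all eigenvalues of finite trees; it is the set of totally real algebraic integers \cite{Sal1}.

Put $A=A_\cT$. If $A\psi=\pm i\psi$ with $\psi\in\ell^2$, then $\|\psi\one_{S_j}\|^2\le|\psi(v_j)\psi(v_{j+1})|\to0$. So $A$ is essentially self-adjoint on the finitely supported functions. Let $\mu_u$ be its spectral measure at $u$. The limiting eigenvalue distribution of $\cT_n$ is $\mu=\E\mu_o$; see \cite[Theorem 4.1]{BES} and \cite[Proposition 1.4]{BSV}. The Stieltjes transform of a measure $\nu$ is $\int(z-t)^{-1}\,d\nu(t)$.

Let $W_j(z)$ be the sum of $\langle e_u,(z-A_{H_j})^{-1}e_u\rangle$ over the roots $u$ of $H_j$, and put $V_j=z-W_j$. Note that $W_j-N_j/z$ does not depend on $N_j$. Define rational functions by
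\[
x_{-1}=0,\qquad x_0=1,\qquad x_{j+1}=V_jx_j-x_{j-1}.
\]
For real $\gl\notin\bbA$, every solution of $A\psi=\gl\psi$, square summable or not, is a multiple of the solution $\psi_\gl$ given by
\begin{equation}\label{psi}
\psi_\gl(v_j)=x_j(\gl),\qquad \psi_\gl|_{H_j}=x_j(\gl)\,(\gl-A_{H_j})^{-1}\one_{\text{roots}}.
\end{equation}
On $S_j$ we have $(\gl-A_{S_j})\psi_\gl=x_{j+1}e_{v_j}$. Hence $x_{j+1}(\gl)\ne0$, and
\begin{align*}
r_j(z)&:=\langle e_o,(z-A_{S_j})^{-1}e_{v_j}\rangle=1/x_{j+1},\\
g_j(z)&:=\langle e_{v_j},(z-A_{S_j})^{-1}e_{v_j}\rangle=x_j/x_{j+1}.
\end{align*}
For $\Im z>0$, let $\Gamma_j(z)$ be the diagonal resolvent entry of $\cT\setminus S_{j-1}$ at $v_j$. Then $\Gamma_j=1/(V_j-\Gamma_{j+1})$.

Let $h\in\ell^2$ have spectral measure $\mu_h$. As functions of $u$, the densities of the measures $B\mapsto\langle e_u,\one_B(A)h\rangle$ with respect to $\mu_h$ solve $A\psi=\gl\psi$ for $\mu_h$-a.e.\ $\gl$. For $h=e_o$ and $\gl\notin\bbA$ this solution is $\psi_\gl$, so the Cauchy--Schwarz inequality gives
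\begin{equation}\label{dom}
x_j^2\,d\mu_o\le d\mu_{v_j}\qquad\text{on }\R\setminus\bbA .
\end{equation}
If $h=\one_{\R\setminus\bbA}(A)h$ is orthogonal to the cyclic subspace of $e_o$, then the solution vanishes at $o$, hence everywhere, and $h=0$. Thus $\mu_o$ determines the spectral type of $A$ outside $\bbA$.

For a finite rooted tree $S$, let $\cN(S)$ be the span of the eigenvectors that vanish at the root. Its orthogonal complement is the cyclic subspace of the root. If $S$ is a fringe subtree of a larger tree, these eigenvectors, extended by zero, are eigenvectors of the larger tree. In particular $\cN(S_j)$ increases with $j$. The next lemma is a standard kind of dimension count; see \cite{Sal2} for more on atoms.

\begin{lemma}\label{Latom}
Almost surely, $\ker(A-a)$ lies in the closure of $\bigcup_j\cN(S_j)$ for every $a\in\bbA$.
\end{lemma}

\begin{proof}
Let $\Pi$ project onto the vectors in $\ker(A-a)$ that are orthogonal to all $\cN(S_j)$. This projection does not depend on the choice of $o$. The restriction of such a vector to $P_m$ lies in the cyclic subspace of the root of $P_m$, and $a-A_{P_m}$ maps it to a multiple of the root vector. On that subspace $A_{P_m}$ is a Jacobi matrix, so these restrictions span at most one dimension. Hence $\sum_{u\in P_m}\|\Pi e_u\|^2\le1$. Since $o$ is uniform in $P_m$, and $|P_m|\to\infty$ as $m\to\infty$, we get $\E\|\Pi e_o\|^2=0$. By uniformity again, $\Pi e_u=0$ for all $u\in\bigcup_mP_m=\cT$.
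\end{proof}

Let $\beta_j$ be the spectral measure of the projection of $e_o$ onto $\cN(S_j)$. By Lemma~\ref{Latom}, $\beta_j$ increases to $\mu_o|_\bbA$.

For $b>0$, add a Cauchy distributed potential of scale $b$ at the vertex $v_j$ of $S_j$, and let $\rho_{j,b}$ be the resulting spectral measure at $o$, averaged over the potential. Its Stieltjes transform is the resolvent entry for the potential $-ib$, which equals
\[
\langle e_o,(z-A_{S_j})^{-1}e_o\rangle-\frac{ib\,r_j^2}{1+ibg_j}.
\]
The perturbed matrix has no real eigenvalue on $\cN(S_j)^\perp$. Taking imaginary parts therefore gives Carmona's formula
\begin{equation}\label{car}
\rho_{j,b}=\beta_j+\frac{b\,d\gl}{\pi(x_{j+1}^2+b^2x_j^2)} .
\end{equation}

\section{The decay of the eigenfunctions}\label{Sloc}

In this section and the next we fix a typical $\omega$. Probabilities and expectations are conditional on $\omega$, and constants may depend on it.

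\begin{theorem}\label{Tloc}
Almost surely, $\ell^2(\cT)$ has an orthonormal basis of eigenfunctions of $A$. The eigenspaces of the eigenvalues in $\bbA$ are spanned by finitely supported functions. Every other eigenvalue is simple, and its eigenfunction $\psi$ satisfies
\[
\sum_{u\notin S_j}\psi(u)^2\le e^{-j^2/(5\ga)}\qquad\text{for all large }j.
\]
\end{theorem}

We first show that $\psi_\gl$ decays along the path $(v_j)$. We then show that this decay keeps $\gl$ away from the eigenvalues of the forests $H_j$, so that $\psi_\gl$ cannot grow again inside them.

\subsection{Averaging over the number of leaves}

\begin{lemma}\label{Lavg}
Let $j\ge2$ and $M>0$, and let $\E_j$ denote expectation over $N_j$ alone. Then
\[
\E_j\,\mu_o\{\gl\notin\bbA:|x_{j-1}|\le M|x_j|\}\le2p_j\bigl(1+\pi M\sqrt{\deg o}\,\bigr).
\]
\end{lemma}

\begin{proof}
Write $r=r_{j-1}$ and $g=g_{j-1}$, and put
\[
R=\frac{M^2r^2}{(g+iM)(g-iM)}=\frac1{x_j^2+M^{-2}x_{j-1}^2}.
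\]
This real rational function does not depend on $N_j$, and it is $O(z^{-2})$ at infinity. It has no real poles, because the poles of $r$ are simple and are also poles of $g$. On the set in the statement, $2x_j^2R\ge1$. By \eqref{dom}, the set has $\mu_o$-measure at most $2\int R\,d\mu_{v_j}$.

The Stieltjes transform of $\mu_{v_j}$ is $G=1/(V_j-\Gamma_{j+1}-g)$. Replacing $g$ by $-iM$ gives
\[
\widetilde G=1/(V_j-\Gamma_{j+1}+iM),
\]
which is the Stieltjes transform of a probability measure $\tilde\nu$. We claim that
\begin{equation}\label{swap}
\int R\,d\mu_{v_j}=\int R\,d\tilde\nu .
\end{equation}
Indeed, the partial fraction expansion of $R$ shows that a probability measure $\nu$ with Stieltjes transform $G_\nu$ satisfies
\[
\int R\,d\nu=-2\Re\sum_{\Im z>0}\Res_z(RG_\nu).
\]
In the upper half-plane $\Im g<0$, so $g-iM\ne0$, and $G-\widetilde G=(g+iM)G\widetilde G$. Thus $R(G-\widetilde G)$ is holomorphic there, which proves \eqref{swap}.

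Since $|\widetilde G|\le1/M$, the measure $\tilde\nu$ has the density $-\pi^{-1}\Im\widetilde G(\gl+i0)$. For a.e.\ $\gl$ this is a Cauchy density of scale at least $M$, evaluated at a point $y-N_j/\gl$; neither $y$ nor the scale depends on $N_j$. The sum of such a density over a lattice of spacing $1/|\gl|$ is at most $|\gl|+1/(\pi M)$. Also, $R\,d\gl\le\pi M\rho_{j-1,1/M}$ by \eqref{car}. Therefore
\[
\E_j\int R\,d\tilde\nu\le p_j\int(\pi M|\gl|+1)\,d\rho_{j-1,1/M}.
\]
Finally, $\rho_{j-1,1/M}$ has second moment $\deg o$, because $v_{j-1}\ne o$.
\end{proof}

Take $M=D_j^{1/4}$. By \eqref{pj} the expected bounds are summable over $j$. Hence a.s., for $\mu_o$-a.e.\ $\gl\notin\bbA$,
\begin{equation}\label{decay}
|x_j(\gl)|\le D_j^{-1/4}|x_{j-1}(\gl)|\qquad\text{for all large }j.
\end{equation}

\subsection{Avoiding resonances}
For $\gl\notin\bbA$ define
\[
d_i=\min\{1,\dist(\gl,\{0\}\cup\spec H_i)\},\qquad
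K_i=\frac{2+|\gl|+|S_i|}{d_i},\qquad
\Lambda_I=\prod_{i=0}^IK_i .
\]

\begin{lemma}\label{Lpert}
Let $\gl\notin\bbA$ and let $a$ be real with $|a-\gl|\le\Lambda_I^{-6}$. Then $a\notin\{0\}\cup\spec H_i$ for $i\le I$, so that \eqref{psi} defines $\psi_a$ on $S_I\cup\{v_{I+1}\}$. On this set, $\|\psi_a-\psi_\gl\|\le|a-\gl|\Lambda_I^7$. Moreover, if $i\le I$ and $|x_{i+1}(\gl)|\le\frac12|x_i(\gl)|$, then $|x_{i+1}(a)|<|x_i(a)|$.
\end{lemma}

\begin{proof}
We have $K_i\ge3$ and $|a-\gl|\le d_i/2$. The resolvent identity gives $|V_i(a)-V_i(\gl)|\le|a-\gl|K_i^2$. The transfer matrix $\bigl(\begin{smallmatrix}V_i&-1\\1&0\end{smallmatrix}\bigr)$ and its inverse have norm at most $K_i$ at $\gl$, and at most $2K_i$ at $a$. So the vectors $X_i=(x_{i+1},x_i)$, $i\le I$, satisfy $\Lambda_I^{-1}\le|X_i(\gl)|\le\Lambda_I$, and by telescoping
\[
|X_i(a)-X_i(\gl)|\le|a-\gl|(I+1)2^I\Lambda_I^2\le|a-\gl|\Lambda_I^3\le\tfrac19|X_i(\gl)|.
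\]
This gives the last assertion. By \eqref{psi} and the resolvent identity, $\psi_a-\psi_\gl$ has norm at most $4|a-\gl|\Lambda_I^4$ on each $H_i$. Summing over $i$ gives the norm bound.
\end{proof}

Put $\eta_j=\exp(-j^{1.1})$. Call a sequence of random finite sets $B_j\subset\R$ \emph{admissible} if, for large $j$, $\E|B_j|\le e^{Cj}$ and $B_j$ is a function of the tree that does not depend on the $N_i$ with $i\le j^{0.51}$.

\begin{lemma}\label{Lavoid}
Let $(B_j)$ be admissible. Almost surely, for $\mu_o$-a.e.\ $\gl\notin\bbA$, we have $\log\Lambda_I=O(I^{2.1})$, and $\dist(\gl,B_j)\ge5\eta_j$ for all large $j$.
\end{lemma}

\begin{proof}
Let $I=I(j)=\lfloor j^{0.51}\rfloor$, and condition on everything except the $N_i$ with $I/2\le i\le I$. Take $a\in B_j$ with $0<|a|\le I$ and $a\notin\spec H_i$ for $i\le I$. Consider the event that
\begin{equation}\label{ev}
|x_{i+1}(a)|<|x_i(a)|\qquad\text{for all }I/2\le i\le I .
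\end{equation}
Reveal the $N_i$ in increasing order of $i$. The $i$th inequality confines $N_i/a$ to an interval of length $2$. So \eqref{ev} has probability at most
\[
\prod_{I/2\le i\le I}(2I+1)p_i\le e^{-cI^2}.
\]
Since $\sum_j\exp(Cj-cj^{1.02})<\infty$, a.s.\ no such $a\in B_j$ satisfies \eqref{ev} when $j$ is large. By Lemma~\ref{Lpert}, every $\gl\notin\bbA$ satisfying \eqref{decay} then has
\begin{equation}\label{far}
\dist(\gl,B_j)>\Lambda_{I(j)}^{-6}\qquad\text{for all large }j .
\end{equation}

Apply \eqref{far} to the admissible sequence $\{0\}\cup\spec H_j$. For large $j$ we obtain
\[
\log K_j\le Cj+6\sum_{i\le j^{0.51}}\log K_i .
\]
Since $0.51\cdot2.1=1.071<1.1$, induction gives $\log K_j=O(j^{1.1})$, with a constant depending on $\gl$ and the tree. Hence $\log\Lambda_I=O(I^{2.1})$ and $\log\Lambda_{I(j)}=O(j^{1.071})$. Inserting this in \eqref{far} completes the proof.
\end{proof}

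\begin{proof}[Proof of Theorem~\ref{Tloc}]
Let $\gl\notin\bbA$ satisfy \eqref{decay} and the conclusion of Lemma~\ref{Lavoid} for the sets $\{0\}\cup\spec H_j$. Since $\log D_j\sim j/\ga$, we have $x_j^2\le\exp(-(1+o(1))j^2/(4\ga))$. By \eqref{psi},
\[
\|\psi_\gl\one_{H_j}\|^2\le x_j^2\,|S_j|\,\eta_j^{-2}=x_j^2\,e^{o(j^2)}.
\]
So $\psi_\gl$ is square summable and satisfies the stated bound. Thus $\mu_o$-a.e.\ $\gl\notin\bbA$ is an eigenvalue. The eigenvalues form a countable set, as does $\bbA$, so $\mu_o$ is purely atomic. Hence $A$ has pure point spectrum.

An eigenvalue outside $\bbA$ is simple by \eqref{psi}. It is an atom of $\mu_o$, because $\psi_\gl(o)=1$. Therefore all statements made for $\mu_o$-a.e.\ $\gl$ apply to it, including the bound. Lemma~\ref{Latom} covers the eigenvalues in $\bbA$.
\end{proof}

\section{The limiting distribution of the eigenvalues}\label{Sac}

\begin{theorem}\label{Tac}
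The limit law $\mu$ has no singular continuous part. More precisely, $\mu=\mu|_\bbA+f(\gl)\,d\gl$ for some $f\ge0$, and $\kappa:=\int f$ lies in $(0,1)$.
\end{theorem}

\begin{remark}
This is consistent with Theorem~\ref{Tloc}. Each $\mu_o$ is purely atomic, but its atoms outside $\bbA$ are at random positions.
\end{remark}

Let $\bar\mu=\E\mu_o$, where the expectation is still conditional on $\omega$. We approximate $\bar\mu$ by
\[
\mu^{(j)}=\E\rho_{j,1}=\E\beta_j+f_j\,d\gl,\qquad f_j=\E\frac1{\pi(x_j^2+x_{j+1}^2)} .
\]

\subsection{The error of the approximation}

\begin{lemma}\label{Lweak}
Fix $J$. For large $j$, every $\chi:\R\to[0,1]$ with support in $[-J,J]$ and Lipschitz constant at most $\exp(j^{1.2})$ satisfies
\[
\Bigl|\int\chi\,d\mu^{(j)}-\int\chi\,d\bar\mu\Bigr|\le e^{-j}.
\]
\end{lemma}

\begin{proof}
Let $z=\gl+i\eta$, with $|\gl|\le J$ and $\eta=\exp(-j^{1.3})$. Write $G(u,v)$ for the entries of $(z-A)^{-1}$. The compression of this resolvent to $S_j$ is the resolvent of $S_j$ with potential $\Gamma_{j+1}$ at $v_j$. So the Stieltjes transforms of $\mu_o$ and $\rho_{j,1}$ at $z$ differ by at most $2\eta^{-2}|G(o,v_j)|$, and also by at most $2/\eta$. Further,
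\[
G(o,v_j)=G(o,v_{\lfloor j/2\rfloor})\prod_{j/2<l\le j}\Gamma_l ,
\]
and each factor has modulus at most $1/\eta$.

Reveal $N_j,N_{j-1},\dots$ in this order, with everything else fixed. For $j/2<l\le j$, the conditional probability that $|\Gamma_l|>D_l^{-1/4}$ is at most $(2|z|D_l^{1/4}+1)p_l\le e^{-cj}$. So, except with probability $2^j\exp(-cj^{1.6})$, this happens for at most $j^{0.6}$ indices $l$. In that case
\[
|G(o,v_j)|\le\exp(2j^{1.9}-cj^2).
\]
Hence the transforms of $\bar\mu$ and $\mu^{(j)}$ at $z$ differ by at most $\exp(-j^{1.5})$.

Let $\tilde\chi$ be the convolution of $\chi$ with the Cauchy density of scale $\eta$. The integrals of $\tilde\chi$ against the two measures then differ by at most $J\exp(-j^{1.5})$. Finally, $\|\chi-\tilde\chi\|_\infty\le C(\eta\exp(j^{1.2}))^{1/2}$.
\end{proof}

\subsection{Smoothing by one generation}
Let $\ell\ge1$. A \emph{test individual} of order $\ell$ is one with age $a\in[\ell,\ell+1]$ and parameter $\xi\in[1,2]$. Let $F_\ell$ be the forest below a random test individual. That is, $F_\ell\sim\cF(\xi e^a,a)$, where the law of $(a,\xi)$ is the normalized restriction of $e^{-a}da\otimes\mathrm{Gamma}(\ga)$. Put
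\[
\Sigma_j=\{0\}\cup\spec H_{j+1}\cup\spec F_j ,
\]
so that $\E|\Sigma_j|\le e^{Cj}$. Let $B_j$ be a maximal $3\eta_j$-separated subset of
\[
\{\gl:\P(\dist(\gl,\Sigma_j)\le\eta_j)>e^{-j}\}.
\]
Then $|B_j|\le e^j\,\E|\Sigma_j|$. Given $\omega$, the sets $B_j$ are deterministic, so they are admissible. Define
\[
\cG_J=\{\gl\notin\bbA:\ 1/J\le|\gl|\le J,\ \dist(\gl,B_j)\ge5\eta_j\text{ for all }j\ge J\}.
\]
By Lemma~\ref{Lavoid}, $\bar\mu$-a.e.\ $\gl\notin\bbA$ lies in some $\cG_J$. So does Lebesgue-a.e.\ $\gl$, since $\sum|B_j|\eta_j<\infty$.

\begin{lemma}\label{Lstep}
Fix $J$. There are $j_0$, a summable sequence $(\varepsilon_j)$, and functions $w_j\ge0$ with $\int w_j\le\varepsilon_j$, such that
\[
f_{j+1}(\gl)\ge f_j(\gl)-w_j(\gl)
\]
whenever $j\ge j_0$, $\gl\notin\bbA$ and $\dist(\gl,\cG_J)\le\eta_j$. The same holds, with the same $j_0$ and $\varepsilon_j$, if $f_j$ and $f_{j+1}$ are computed conditionally on $S_{j-1}$.
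\end{lemma}

\begin{proof}
Constants may depend on $J$, and $j$ is large. Put $D=D_j$ and $\ell=\lfloor\sqrt j\rfloor$. The point $\gl$ has distance at least $4\eta_j$ from $B_j$ and at least $4\eta_\ell$ from $B_\ell$. By the maximality of these sets, and Markov's inequality for the sizes of the forests, we have:
\begin{itemize}
\item[(a)] with probability at least $1-2e^{-j}$, $\ 1+V_{j+1}(\gl)^2\le\exp(j^{1.2})$;
\item[(b)] with probability at least $1/2$, the sum $s$ of the root resolvent entries at $\gl$ of the trees in $F_\ell$ with more than one vertex satisfies $|s|\le\exp(j^{0.6})$.
\end{itemize}

Each tree in $H_j$ contributes one term to $W_j(\gl)$. Let $U$ be the sum of the terms of modulus at most $2J$, which include those of the leaves. Then $U$ is compound Poisson, it is independent of $W_j-U$, and $\E(U-\E U)^4\le CD^2$. If $\pi_U$ is its jump intensity and $\phi$ its characteristic function, then $-\log|\phi(t)|=\int(1-\cos tu)\,d\pi_U(u)$. We claim that
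\begin{equation}\label{cf}
|\phi(t)|\le
\begin{cases}
\exp(-cDt^2),&|t|\le1/(2J),\\
\exp(-D^{1/2}),&1/(2J)\le|t|\le\exp(j^{1.3}).
\end{cases}
\end{equation}
The leaves give the first bound.

For the second bound, let $t>0$ and consider the children of $v_j$ that are test individuals of order $\ell$. Their total intensity is at least $cDe^{-\ell}$. Condition on the age, the parameter and the sum $s$ of such a child, and assume the bound in (b). Its number $N$ of leaf children is Poisson with a mean $\gamma\asymp e^\ell$. Its contribution to $W_j$ is
\[
u(N)=\frac{\gl}{y-N},\qquad y=\gl(\gl-s).
\]
Choose a block of integers $n_0,\dots,n_0+j$ at distance between $\sqrt\gamma$ and $2\sqrt\gamma$ from $\gamma$, on the side of $\gamma$ opposite to $y$. Each $n$ in the block satisfies
\[
\P(N=n)\ge c\gamma^{-1/2},\qquad \sqrt\gamma\le|y-n|\le\exp(2j^{0.6}),\qquad |u(n)|\le1 .
\]
The $k$th finite difference of $u$ at $n_0$ has modulus
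\[
\delta_k=\frac{|\gl|\,k!}{\prod_{i=0}^k|y-n_0-i|}.
\]
Thus $c\exp(-2j^{0.6})\le\delta_0\le1$, and
\[
\exp(-2j^{0.6})\le\delta_k/\delta_{k-1}\le\exp(-\sqrt j/3),\qquad1\le k\le j .
\]
The least $k$ with $t\delta_k\le1$ is therefore at most $j^{0.9}$, and it satisfies $t\delta_k\ge\exp(-j^{0.7})$. The finite difference is an integer combination of $u(n_0),\dots,u(n_0+k)$, and the moduli of its coefficients sum to $2^k$. Hence, for some $i\le k$,
\[
\dist\bigl(t\,u(n_0+i),2\pi\mathbb Z\bigr)\ge2^{-k}\exp(-j^{0.7})\ge\exp(-j^{0.9}).
\]
It follows that $-\log|\phi(t)|\ge D\exp(-4j^{0.9})\ge D^{1/2}$, which proves \eqref{cf}.

For $\Im\zeta>0$, let $\mathsf c_\zeta(y)=\Im\zeta/(\pi|y-\zeta|^2)$ be the Cauchy density, and let $h_\zeta(y)=\E\,\mathsf c_\zeta(y-U)$. Suppose that $|\zeta|\le1$ and $\Im\zeta\ge\exp(-j^{1.2})$. The Fourier transforms of $\mathsf c_\zeta$ and $\mathsf c_i$ differ by at most $C|t|$, and both are bounded by $\exp(-|t|\Im\zeta)$. So \eqref{cf} and Fourier inversion give $\|h_\zeta-h_i\|_\infty\le C/D$.

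Let $b=D^{0.7}$ and $\Delta=|y-\E U|$. If $\Delta\le b$, then $h_{ib}(y)\ge c/b$. If $\Delta>b$, then $h_{ib}(y)\ge cb/\Delta^2$, while the fourth moment bound gives $h_i(y)\le C(\Delta^{-2}+D^2\Delta^{-4})$. Using $h_\zeta\ge0$ in the second case, we find for all real $y$ that
\begin{equation}\label{hh}
h_\zeta(y)\ge h_i(y)-CD^{-0.1}h_{ib}(y).
\end{equation}

Now put $y_j=x_{j+1}/x_j=\gl-g_{j-1}-W_j$ and $\zeta=1/(V_{j+1}-i)$. The recursion for $x_{j+2}$ gives
\[
f_j=\E\bigl[x_j^{-2}\mathsf c_i(y_j)\bigr],\qquad f_{j+1}=\E\bigl[x_j^{-2}\mathsf c_\zeta(y_j)\bigr].
\]
Also, $f_j^*:=\E[x_j^{-2}\mathsf c_{ib}(y_j)]$ has integral at most $1$, by \eqref{car}. The tree $S_{j-1}$, which determines $x_j$ and $g_{j-1}$, and the variables $U$, $W_j-U$ and $\zeta$ are independent. We integrate first over $U$, and use \eqref{hh} on the event in (a). This gives
\[
f_{j+1}\ge f_j-2e^{-j}f_j-CD_j^{-0.1}f_j^*,
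\]
as required. The argument applies unchanged when $S_{j-1}$ is fixed.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Tac}]
Let $K\subset\cG_J$ be compact, and put $\chi_j=(1-\dist(\cdot,K)/\eta_j)_+$. These functions decrease to $\one_K$. For large $j$, Lemma~\ref{Lstep} gives $\int\chi_j(f_j-f_{j+1})_+\le\varepsilon_j$. Since $\beta_j$ increases, Lemma~\ref{Lweak} gives $\int\chi_j(f_{j+1}-f_j)\le2e^{-j}$. Hence, for a large $j_1$, the function
\[
F=f_{j_1}+\sum_{j\ge j_1}\chi_j|f_{j+1}-f_j|
\]
is integrable. By induction, $\chi_jf_j\le F$ for all $j\ge j_1$.

Suppose that $K$ has Lebesgue measure zero. Then $\int\chi_jf_j\to0$ by dominated convergence. By Lemma~\ref{Lweak},
\[
\bar\mu(K)\le e^{-j}+\int\chi_jf_j+\int_\bbA\chi_j\,d\bar\mu\longrightarrow\bar\mu(K\cap\bbA)=0 .
\]
By inner regularity, $\bar\mu$ is absolutely continuous on each $\cG_J$, and so on $\R\setminus\bbA$. Averaging over $\omega$ gives the decomposition of $\mu$. Since $\mu$ has atoms \cite{BES}, $\kappa<1$.

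It remains to check that $\kappa>0$. Choose $J$ and a compact set $K\subset\cG_J\cap[\frac12,1]$ of Lebesgue measure at least $\frac14$. For $k\ge\max(j_0,2)$, let $E_M$ be the event that $H_0$ is a path with $M$ vertices, rooted at one end, and that $H_1,\dots,H_{k-1}$ are empty. It has positive probability. On $E_M$, the density of $\rho_{k,1}$ at $\gl=2\cos\vartheta$ is
\[
-\frac1\pi\Im\frac1{\gl-W_0-\Gamma},\qquad W_0=\cos\vartheta-\sin\vartheta\cot((M+1)\vartheta).
\]
Here $\Gamma$ is the resolvent entry at $v_1$ of $S_k\setminus S_0$ with potential $-i$ at $v_k$. It does not depend on $M$, and $\Im\Gamma<0$ for $\gl\notin\bbA$.

For irrational $\vartheta/\pi$, the values of $W_0$ are equidistributed with respect to a Cauchy law as $M$ varies. So the Ces\`aro means of the densities converge to
\[
-\frac1\pi\Im\frac1{e^{i\vartheta}-\Gamma}\ge\frac{\sin\vartheta}{\pi(1+|\Gamma|)^2}.
\]
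As $\Gamma$ is the Stieltjes transform of a probability measure, the set $\{|\Gamma|>t\}$ has Lebesgue measure at most $C/t$, with $C$ absolute \cite{Loo}. By Fatou's lemma there is an absolute $c_0>0$ such that, for every $k$, some $M$ gives $\int_Kf_k\ge c_0$ conditionally on $E_M$.

Take $k$ with $\sum_{j\ge k}\varepsilon_j\le c_0/2$. By the conditional form of Lemma~\ref{Lstep}, $\int_Kf_j\ge\P(E_M)c_0/2$ for all $j\ge k$. Lemma~\ref{Lweak}, applied to $\chi_j$, now gives $\bar\mu(K)>0$.
\end{proof}

\section{The eigenvectors and eigenvalues of the finite tree}

From now on we do not condition on $\omega$. Let $\gl_1,\dots,\gl_n$ be the eigenvalues of $\cT_n$, listed with multiplicity.

\begin{theorem}\label{Tfin}
The number of distinct eigenvalues of $\cT_n$ and the number of simple eigenvalues are both $\kappa n+o_p(n)$. For every $\varepsilon>0$ there is an $L$ such that the following holds with probability tending to $1$. There is an orthonormal basis of eigenvectors of $\cT_n$ in which all but $\varepsilon n$ vectors have at least $1-\varepsilon$ of their squared norm on a single fringe subtree with at most $L$ vertices.
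\end{theorem}

\begin{theorem}\label{Tpoi}
Let $\gl_*$ be a random variable with a density, independent of $\cT_n$. Jointly with $\gl_*$, the point process
\[
\sum_{i=1}^n\delta_{n(\gl_i-\gl_*)}
\]
converges in distribution to a process that, given $\gl_*$, is a Poisson process on $\R$ of constant intensity $f(\gl_*)$.
\end{theorem}

Both theorems follow by matching most of the eigenvalues of $\cT_n$ with eigenvalues that belong to independent pieces.

\subsection{Regular eigenvalues}
Let $m=\lfloor\exp((\log n)^{0.7})\rfloor$, and fix a finite-valued Borel version of $f$. Let $\gl\notin\bbA$ be an eigenvalue of $\cT$, with unit eigenfunction $\psi$. Call $\gl$ \emph{confined} if $P_m$ exists and $\psi$ has norm at most $n^{-5}$ on the set formed by $\cT\setminus P_m$ and the root of $P_m$. Call $\gl$ \emph{regular} if it is confined, no other confined eigenvalue lies within $n^{-1/2}$ of it, and $f(\gl)\le\sqrt n$. These notions do not depend on the position of $o$ in $P_m$. There are at most $2|P_m|$ confined eigenvalues, by Bessel's inequality.

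\begin{lemma}\label{Lreg}
Almost surely, each eigenvalue $\gl\notin\bbA$ of $\cT$ is regular for all large $n$.
\end{lemma}

\begin{proof}
Write $P_m=S_J$, so that $J\asymp(\log n)^{0.7}$. By Theorem~\ref{Tloc}, $\gl$ is confined for large $n$. Suppose that $a\ne\gl$ is confined and $|a-\gl|\le n^{-1/2}$.

Put $I=\lfloor J^{0.6}\rfloor$. By Lemma~\ref{Lavoid}, $\log\Lambda_I=O(J^{1.26})=o(\log n)$. So Lemma~\ref{Lpert} shows that $\|\psi_a-\psi_\gl\|\le n^{-1/3}$ on $S_I$. In particular,
\[
|x_I(a)|\le\exp(-cJ^{1.2})+n^{-1/3}.
\]
The sets $\spec(S_j\setminus S_{\lfloor j^{0.6}\rfloor})$ are admissible. Hence $a$ has distance at least $\eta_J$ from the spectrum of $S_J\setminus S_I$. On that set, $\psi_a$ solves the eigenvalue equation with sources $x_I(a)$ and $x_{J+1}(a)$. Therefore
\[
\|\psi_a\one_{S_J\setminus S_I}\|\le\eta_J^{-1}\bigl(|x_I(a)|+n^{-5}\|\psi_a\|\bigr)=o(1+\|\psi_a\|).
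\]
Outside $S_J$ the norm of $\psi_a$ is at most $n^{-5}\|\psi_a\|$, and outside $S_I$ the norm of $\psi_\gl$ is $o(1)$. Altogether $\|\psi_a-\psi_\gl\|=o(1+\|\psi_a\|)$. This is impossible for large $n$, since $\psi_a\perp\psi_\gl$ and $\|\psi_\gl\|\ge1$.
\end{proof}

For each $s\le m$, take $\lfloor\E Y_s\rfloor$ independent copies of $(\cT,P_m)$ conditioned on $|P_m|=s$. By Lemma~\ref{Lpiece},
\[
\sum_{s\le m}s\,\bigl|Y_s-\lfloor\E Y_s\rfloor\bigr|=o_p(n).
\]
So the pieces $P_m$ of these copies can be coupled with the $m$-pieces of $\cT_n$ in such a way that the uncoupled pieces, on both sides, have $o_p(n)$ vertices in total.

Let $\Xi_n$ be the point process of the regular eigenvalues of all the copies. Let $\nu_s$ be the intensity measure contributed by one copy of size $s$. Since $o$ is uniform in $P_m$,
\begin{equation}\label{int}
\sum_{s\le m}\frac{q_s}{s}\,\nu_s=\E\sum_{\gl\text{ regular}}\frac{\psi(o)^2}{\|\psi\one_{P_m}\|^2}\,\delta_\gl .
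\end{equation}
By Theorems \ref{Tloc} and \ref{Tac}, $\E\sum_{\gl\notin\bbA}\psi(o)^2\delta_\gl=f\,d\gl$, where the sum is over all eigenvalues outside $\bbA$. By Lemma~\ref{Lreg}, the measure \eqref{int} therefore converges to $f\,d\gl$ in total variation. Together with Lemma~\ref{Lpiece}, this shows that $\Xi_n$ has an intensity $n\tilde f_n(\gl)\,d\gl$ with
\begin{equation}\label{fn}
\tilde f_n\le2\sqrt n,\qquad \tilde f_n\to f\quad\text{in }L^1 .
\end{equation}
The copies are independent and each contributes at most $2m$ points. By Chebyshev's inequality, $\Xi_n$ has $\kappa n+o_p(n)$ points.

\subsection{Matching the eigenvalues}
Let $\cN_L$ be the direct sum of the spaces $\cN(P)$ over the $L$-pieces $P$ of $\cT_n$. By the convergence of fringe subtrees, $n^{-1}\dim\cN_L$ converges in probability to the expected squared norm of the projection of $e_o$ onto $\cN(P_L)$. By Lemma~\ref{Latom}, this limit increases to $\mu(\bbA)=1-\kappa$ as $L\to\infty$.

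Let $L_n\to\infty$ so slowly that $\dim\cN_{L_n}=(1-\kappa)n+o_p(n)$, and that the set $\bbA_n$ of eigenvalues of trees with at most $L_n$ vertices has at most $\sqrt n$ elements. Then $\cT_n$ has at most $\kappa n+o_p(n)$ eigenvalues outside $\bbA_n$, counted with multiplicity.

Discard the points of $\Xi_n$ that come from uncoupled pieces. Discard also those that lie within $n^{-2}$ of $\bbA_n$ or of another point of $\Xi_n$. Two points that close must come from different copies, which are independent. So by \eqref{fn}, the expected number discarded in the second step is $O(\sqrt n)$. There remain $\kappa n+o_p(n)$ points.

Let $\gl$ be a remaining point, with eigenfunction $\psi$ and piece $P$. We regard $\psi\one_P$ as a vector on $\cT_n$. Since $\gl$ is confined,
\[
\|(A_{\cT_n}-\gl)\psi\one_P\|\le2n^{-5},
\]
so $\cT_n$ has an eigenvalue within $3n^{-5}$ of $\gl$. The open intervals of length $n^{-2}$ centred at the remaining points are disjoint, and they avoid $\bbA_n$. Each of them contains an eigenvalue. Comparing the two counts, we see that all but $o_p(n)$ of them contain exactly one eigenvalue, counted with multiplicity.

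Call these eigenvalues \emph{matched}. A matched eigenvalue is simple, and by the spectral theorem its unit eigenvector is, up to sign, within $O(n^{-3})$ of $\psi\one_P$. There are $\kappa n+o_p(n)$ matched eigenvalues, and only $o_p(n)$ eigenvalues are neither matched nor in $\bbA_n$.

\begin{proof}[Proof of Theorem~\ref{Tfin}]
The two counts follow from the last paragraph, since $|\bbA_n|\le\sqrt n$.

We may assume $\varepsilon<1$. Call a unit eigenfunction of $\cT$ \emph{$L$-spread} if it has less than $1-\varepsilon/2$ of its squared norm on every fringe subtree with at most $L$ vertices. Let $\sigma_L$ be the expected sum of $\psi(o)^2$ over the $L$-spread eigenfunctions with eigenvalue outside $\bbA$. By dominated convergence, $\sigma_L\to0$ as $L\to\infty$. As in \eqref{int}, and by Chebyshev's inequality, at most $2\sigma_Ln+o_p(n)$ points of $\Xi_n$ have $L$-spread eigenfunctions. For each other point, the fringe subtree carrying the mass meets $P_m$, and so lies in $P_m$ once $m\ge L$.

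Choose $L$ so large that $\sigma_L<\varepsilon/5$ and that the limit of $n^{-1}\dim\cN_L$ exceeds $1-\kappa-\varepsilon/2$. Take the matched eigenvectors, together with an orthonormal basis of eigenvectors of $\cN(P)$ for each $L$-piece $P$. Any completion to an orthonormal basis of eigenvectors has the stated property.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Tpoi}]
By approximation in total variation, we may assume that $\gl_*$ has a bounded density. We also take it independent of the copies. The unmatched eigenvalues of $\cT_n$ and the unmatched points of $\Xi_n$ occupy $o_p(n)$ distinct positions. For any fixed $C$, with probability tending to $1$, none of these lies within $C/n$ of $\gl_*$. Matched points differ by at most $3n^{-5}$. It therefore suffices to prove the result for $\Xi_n$.

Given $\gl_*$, the process $\Xi_n$ is a sum of independent processes. Fix a bounded interval $I$. For large $n$, each summand has at most one point in $\gl_*+I/n$, by regularity. The largest probability that a summand has such a point is at most $\sum_{s\le m}\nu_s(\gl_*+I/n)$, which has expectation $O(m^2/n)=o(1)$. The sum of these probabilities over all summands is
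\[
n\int_{\gl_*+I/n}\tilde f_n ,
\]
and by \eqref{fn} this tends to $f(\gl_*)|I|$ in probability.

Every subsequence has a further subsequence along which both limits hold a.s.\ for all intervals with rational endpoints. Along it, the Poisson limit theorem for null arrays of point processes \cite[Theorem 16.18]{Kal} applies conditionally on $\gl_*$. This proves the theorem.
\end{proof}

\begin{remark}
Theorem~\ref{Tpoi} cannot hold at every fixed point, because the atoms of $\mu$ are dense. We have not proved that it holds at Lebesgue-almost every fixed point.
\end{remark}

\begin{remark}
The proofs use the exponential growth of the number of leaves at $v_j$. This fails for the other two families of increasing trees that can be grown one vertex at a time, the recursive trees and the $d$-ary increasing trees. Localization for those families is not settled here.
\end{remark}

\end{document}
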